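\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\n}{\mathfrak n}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Mor}{Mor}

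\title[Rational curves along foliations of arbitrary codimension]
{Rational curves along foliations of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A purely transcendental foliation $\F$ on a rationally connected manifold is, after a generically finite base change, obtained by quadratures from the pull-back of a foliation of dimension at most $K_\F\cdot C$, where $C$ is any very free rational curve. Every foliation of degree $d$ on $\PP^n$ comes in this way from a foliation of dimension at most $d/2$, and this is sharp. On a uniruled manifold, a primitive foliation along which non-tangent free rational curves deform is a pull-back or is transversely homogeneous.
\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be a singular holomorphic foliation on a complex projective manifold $X$, and let $f:\PP^1\to X$ be a general free rational curve. The sections of $f^*T_\F$ deform $f$ along the leaves. Positive summands of $f^*T_\F$ lead to algebraic subvarieties of the leaves, in line with the criteria of Bogomolov--McQuillan \cite{BM} and Campana--P\u aun \cite{CP}. Trivial summands escape these criteria, and the deformations they produce can be transcendental.

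When $\F$ has codimension one, Loray, Pereira and Touzet proved that transcendental deformations force $\F$ to be transversely projective (\cite[Theorem 6.5]{LPT1} and \cite[Theorem 2]{LPT2}). This is a key step in their description of foliations with trivial canonical class and of foliations of degree three on $\PP^3$. Their argument uses the classification of finite-dimensional Lie algebras of rational vector fields on a curve. With foliations of higher codimension in view, Casale, Loray, Pereira and Touzet \cite{CLPT} later normalized primitive Lie algebras of rational vector fields in any dimension.

Here we obtain the corresponding results for foliations of arbitrary dimension and codimension.

By a \textit{family of free curves} we mean an irreducible variety $M$, \'etale over the locus of non-constant free morphisms in $\Mor(\PP^1,X)$. A general $f\in M$ avoids the singular set of $\F$, and we set
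\[
   \nu=\nu(\F,M)=\#\{\,i \mid a_i<0\,\},\qquad\text{where } f^*T_\F\simeq\OO(a_1)\oplus\cdots\oplus\OO(a_m).
\]
Thus $f$ deforms along $\F$ exactly when $\nu$ is smaller than $m=\dim\F$. Throughout, $n$ is the dimension of $X$ and $q=n-m\geq1$ is the codimension of $\F$.

\subsection{Integration by quadratures}
We say that $\F$ is \textit{obtained by quadratures} from a foliation $\G\supset\F$ if $T_\F$ is the common kernel of rational sections $\eta_1,\ldots,\eta_r$ of $\Omega^1_\G$ which are closed along the leaves of $\G$. The case $r=0$, $\F=\G$ is allowed. The leaves of $\F$ are then the level sets of the primitives $\int\eta_i$ in the leaves of $\G$.

A foliation is \textit{purely transcendental} if no algebraic curve through a very general point is tangent to it. Every foliation is the pull-back of a purely transcendental one under a dominant rational map.

The family $M$ is \textit{connecting} if no foliation of positive codimension on $M$ contains the fibers of all the maps $f\mapsto f(t)$, $t\in\PP^1$. Families of very free curves are connecting, so the following statement applies on every rationally connected manifold.

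\begin{thm}\label{THM:A}
Let $\F$ be a foliation on a projective manifold $X$ and let $M$ be a connecting family of free curves. There exist a dominant generically finite morphism $\rho:X'\to X$, a dominant rational map $\pi:X'\dashrightarrow Y$ and a foliation $\HH$ on $Y$ such that $\rho^*\F$ is obtained by quadratures from $\pi^*\HH$, and
\[
     \dim\HH\le\nu(\F,M).
\]
If $\F$ is purely transcendental, then $\nu(\F,M)\le\deg f^*K_\F$.
\end{thm}

The last bound involves neither the dimension nor the codimension of $\F$. On projective spaces no base change is needed. Recall that the degree $d$ of a foliation on $\PP^n$ is defined by $K_\F=\OO(d-m)$.

\begin{thm}\label{THM:B}
Let $\F$ be a foliation of degree $d$ on $\PP^n$. There exist a dominant rational map $\pi:\PP^n\dashrightarrow Y$ and a foliation $\HH$ on $Y$ of dimension at most $d/2$ such that $\F$ is obtained by quadratures from $\pi^*\HH$.
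\end{thm}

In particular, the integration of any foliation of degree three on $\PP^n$ reduces to that of at most one rational vector field, followed by quadratures.

\begin{remark}
The bound $d/2$ is attained for every even $d$, see Subsection \ref{SS:sharp}. Quadratures cannot be omitted: a very general space of $m$ diagonal vector fields on $\PP^n$ defines a purely transcendental foliation with $\nu=0$ and $d=m$.
\end{remark}

\subsection{Primitive foliations}
We call $\F$ \textit{primitive} if, for every dominant generically finite map $\rho:X'\dashrightarrow X$, the only foliations containing $\rho^*\F$ are $\rho^*\F$ and the foliation with one leaf. All foliations of codimension one are primitive.

Let $\h$ be a subalgebra of codimension $q$ of a finite-dimensional Lie algebra $\g$. As in \cite{BP}, $\F$ is \textit{transversely homogeneous} with model $(\g,\h)$ if there is a rational $\g$-valued $1$-form $\Omega$ such that $d\Omega+\frac12[\Omega,\Omega]=0$ and $T_\F$ is the kernel of $\Omega$ modulo $\h$. The pair $(\g,\h)$ is \textit{primitive} if $\h$ is a maximal subalgebra containing no non-zero ideal of $\g$.

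\begin{thm}\label{THM:C}
Let $\F$ be a primitive foliation on a projective manifold $X$, and let $M$ be a family of free curves whose general member is not tangent to $\F$. Then at least one of the following holds:
\begin{enumerate}
\item $\F$ is the pull-back, under a dominant rational map, of a foliation of dimension at most $\nu(\F,M)$;
\item after a generically finite base change, $\F$ is transversely homogeneous with a primitive model.
\end{enumerate}
\end{thm}

For $q=1$ this is the dichotomy of Loray, Pereira and Touzet. In higher codimension and for connecting families, the first alternative always holds.

\begin{cor}\label{COR:D}
Let $\F$ be a primitive foliation of codimension $q\ge2$ and let $M$ be a connecting family of free curves. Then $\F$ is the pull-back of a foliation of dimension at most $\nu(\F,M)$. In particular:
\begin{enumerate}
\item if $\F$ is purely transcendental, then $f^*\Omega^1_\F$ is ample for general $f\in M$;
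\item if $\F$ has degree $d$ on $\PP^n$, then it is a pull-back from a variety of dimension at most $q+d/2$.
\end{enumerate}
\end{cor}

\subsection{Related work}
Foliations of degree two and arbitrary dimension on $\PP^n$ were classified by Corr\^ea and Muniz \cite{CM}. In degree three and codimension one, structure theorems are due to Cerveau and Lins Neto \cite{CLN} and to Loray, Pereira and Touzet \cite{LPT2}. In arbitrary codimension, the bound of Araujo and Druel \cite{AD} on the algebraic rank shows that $\F$ is the pull-back of a foliation of dimension at most $d$. This is informative only when $K_\F$ is negative, that is, for $d<m$. Theorem \ref{THM:B} covers the range $d<2m$. It says nothing for $d\geq 2m$, and we do not prove a bound independent of the degree, such as the one conjectured in codimension one by Cerveau and Lins Neto.

The tangential foliation on $M$ used below comes from \cite{LPT1}. We regard the pull-backs of $\F$ by the maps $f\mapsto f(t)$ as a geometric structure on $M$, for which deformations along $\F$ are Killing fields. By an argument of Gromov \cite{Gr}, used in the meromorphic setting by Dumitrescu \cite{Du}, the orbits of Killing fields are algebraic. A transcendental deformation therefore produces transverse symmetries of $\F$. We show that these form a finite-dimensional Lie algebra by propagating vanishing orders along chains of curves, an idea familiar from the study of Fano manifolds (see \cite{HK}). The center of this algebra gives the quadratures, much as the commuting sheaf of Molino \cite{Mo} describes leaf closures of Riemannian foliations. Barbosa and Pereira \cite{BP} obtained related transverse structures from families of codimension one foliations with a large common subfoliation.

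\section{Tangential deformations and transverse symmetries}\label{S:sym}

\subsection{Algebraic leaves}
A foliation is \textit{algebraically integrable} if its leaves are the fibers of a rational map. We will often use the following standard fact, proved in \cite[Section 2.3]{LPT1} (see also \cite[Section 2]{AD}).

\begin{lemma}\label{L:alg}
Every foliation $\G$ on an algebraic variety contains an algebraically integrable foliation $\G_{\rm alg}$ such that every irreducible subvariety which is tangent to $\G$ and passes through a very general point is tangent to $\G_{\rm alg}$.
\end{lemma}

Recall also that a foliation containing the fibers of a dominant rational map with irreducible general fiber is the pull-back of a foliation on the base.

\subsection{The tangential foliation}
We refer to \cite[Section II.3]{Ko} for free curves. We freely replace $M$ by a non-empty Zariski open subset. In particular all curves in $M$ avoid the singular set of $\F$, and the splitting type of $f^*T_\F$ is constant. The variety $M$ is smooth, $T_fM=H^0(\PP^1,f^*T_X)$, and each map $e_t:M\to X$, $f\mapsto f(t)$, is smooth. Set
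\[
   W=M\times\PP^1,\qquad e:W\to X,\ e(f,t)=f(t),\qquad \E=e^*\F,\qquad \F_t=e_t^*\F,
\]
and let $p:W\to M$ be the projection. The foliations $\E$ and $\F_t$ are regular of codimension $q$, and every slice $M\times\{t\}$ is transverse to $\E$.

The \textit{tangential foliation} is $\T=\bigcap_t\F_t$. Its tangent space at $f$ is $H^0(\PP^1,f^*T_\F)$, so
\begin{equation}\label{E:rank}
     \dim de_t(T_f\T)=m-\nu\qquad\text{for all } t\in\PP^1.
\end{equation}

Let $\K$ be the smallest foliation on $M$ containing all the $\F_t$. We say that $M$ is \textit{transversely connecting} if $\K$ has codimension zero. Since $\F_t$ contains the fibers of $e_t$, connecting families are transversely connecting. If $f$ is very free, then $f^*T_X$ is ample and $T_fM=\ker de_0+\ker de_\infty$. This is why families of very free curves are connecting.

\subsection{Transverse vector fields}
Let $N=e^*N_\F$ be the normal bundle of $\E$. A \textit{transverse vector field} is a local section of $N$ which is flat for the Bott connection $\nabla:N\to\Omega^1_\E\otimes N$. If $y=(y_1,\ldots,y_q)$ is a local submersion defining $\E$, these are the sections $\sum a_j(y)\,\partial/\partial y_j$. They form a sheaf of Lie algebras. Their $k$-jets form an algebraic vector bundle $J^k$ on $W$, which is the pull-back of the analogous bundle $J^k_\F$ on the regular locus of $\F$.

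For $f\in M$, let $\g_f$ be the Lie algebra of transverse vector fields on the formal completion of $W$ along $\{f\}\times\PP^1$.

\begin{prop}\label{P:finite}
If $M$ is transversely connecting, then $\g_f$ has finite dimension for general $f\in M$.
\end{prop}
\begin{proof}
Near a general $f$ there are finitely many holomorphic vector fields, each tangent to some $\F_t$, whose iterated brackets span $T_M$. For a sequence $v_1,\ldots,v_r$ of them, with $v_i$ tangent to $\F_{t_i}$, consider the germs
\[
   \Phi_i:(\C^i,0)\to(M,f),\qquad \Phi_i(s)=\exp(s_iv_i)\circ\cdots\circ\exp(s_1v_1)(f),\qquad 0\le i\le r.
\]
Choose the sequence so that the generic rank of $\Phi_r$ is maximal. Near a general $s$, the image of $\Phi_r$ is a submanifold. By maximality all our vector fields are tangent to it, hence so are their brackets. The generic rank of $\Phi_r$ is therefore $\dim M$. It follows that $\Phi_r^*$ is injective on formal power series: by the chain rule, its kernel is stable under partial derivatives.

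Define integers $k_r=0,k_{r-1},\ldots,k_0$ by descending induction. Given $k_i$, choose $l_i\geq0$ such that
\begin{equation}\label{E:vanish}
    H^0\big(\PP^1,\,J^{k_i}|_{\{f\}\times\PP^1}\otimes\OO(-l_i)\big)=0,
\end{equation}
and set $k_{i-1}=k_i+l_i$. Let $\sigma\in\g_f$ be such that $j^{k_0}\sigma$ vanishes on $\{f\}\times\PP^1$. We claim that
\begin{equation}\label{E:induction}
     (\Phi_i\times\id)^*j^{k_i}\sigma=0\qquad\text{for } 0\le i\le r.
\end{equation}
The left-hand side is a section of a vector bundle on $\operatorname{Spf}\C[[s_1,\ldots,s_i]]\times\PP^1$.

The claim holds for $i=0$. Assume it for $i-1$. At the point $(f,t_i)$, write $\sigma=\sum a_j(y)\,\partial/\partial y_j$ with formal series $a_j$. Since $v_i$ is tangent to $\F_{t_i}$, the function $y(\Phi_i(s),t_i)$ does not depend on $s_i$. The induction hypothesis gives
\[
    (\partial^\alpha a_j)\big(y(\Phi_i(s),t_i)\big)=0\qquad\text{for }|\alpha|\le k_i+l_i .
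\]
By Taylor's formula, $(\partial^\alpha a_j)\big(y(\Phi_i(s),t)\big)$ vanishes to order at least $l_i$ along $t=t_i$ whenever $|\alpha|\le k_i$. Hence so does $(\Phi_i\times\id)^*j^{k_i}\sigma$. If this section were non-zero, its terms of lowest degree in $s$ would contradict \eqref{E:vanish}. This proves \eqref{E:induction}.

For $i=r$ we get $\sigma=0$. Thus $\g_f$ embeds in $H^0(\PP^1,J^{k_0}|_{\{f\}\times\PP^1})$.
\end{proof}

We pass from formal to convergent symmetries by a well-known property of algebraic differential systems.

\begin{lemma}\label{L:connection}
Let $P:E\to E'$ be an algebraic linear differential operator between vector bundles on a smooth variety. Assume that its formal solutions at a general point form a finite-dimensional space. Then, over a dense Zariski open set, there are an algebraic vector bundle $S$ with an algebraic flat connection and an algebraic bundle map $S\to E$ which identifies the holomorphic (resp.\ formal) flat sections of $S$ with the holomorphic (resp.\ formal) solutions of $P$.
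\end{lemma}
\begin{proof}
Let $\mathcal D$ be the sheaf of algebraic differential operators and let $Q$ be the cokernel of the map $\mathcal D\otimes E'^*\to\mathcal D\otimes E^*$ defined by $P$. The graded module of $Q$ for the order filtration is finitely generated over the symmetric algebra of the tangent sheaf. By generic freeness, $Q$ is a free $\OO$-module over a dense open set. The dual of its fiber at a point is the space of formal solutions at that point. So $Q$ has finite rank there, and we take $S=Q^*$.
\end{proof}

When $M$ is transversely connecting, the lemma applies to $p_*\nabla:p_*N\to p_*(\Omega^1_\E\otimes N)$, whose space of formal solutions at $f$ is $\g_f$. After shrinking $M$, we get a flat algebraic bundle $S$ on $M$ with fibers $\g_f$. Its flat sections over an open set $U$ are exactly the holomorphic transverse vector fields on $U\times\PP^1$. We call $S$ the \textit{symmetry bundle}. The jet maps $p^*S\to J^k$ are algebraic, since they are computed from $p^*S\to N$ and the connection. A non-zero transverse vector field on $U\times\PP^1$, with $U$ connected, has a non-zero jet at every point. By Noetherianity, $p^*S\to J^k$ is injective on all fibers for $k$ large.

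\subsection{The main ingredient}
Let $M$ be any smooth variety, of dimension $b$. A \textit{structure} on $M$ is an algebraic section $s$ of the bundle associated with the frame bundle of $M$ and a smooth $\mathrm{GL}_b$-variety $Z$. The Lie derivative $L_\xi s$ along a holomorphic or formal vector field $\xi$ is defined as usual. Its $k$-jet depends linearly on the $(k+1)$-jet of $\xi$. The next lemma is the formal part of Gromov's argument \cite{Gr,Du}. It requires no rigidity assumption.

\begin{lemma}\label{L:Killing}
Let $(s_j)_{j\ge0}$ be structures on $M$. There is an algebraically integrable foliation $\B$ on $M$ such that, for very general $f\in M$,
\[
   T_f\B=\{\,\xi(f)\mid \xi\text{ is a formal vector field at }f\text{ with }L_\xi s_j=0\text{ for all }j\,\}.
\]
\end{lemma}
\begin{proof}
Let $E_k(f)$ be the space of $(k+1)$-jets at $f$ of vector fields $\xi$ such that $L_\xi s_0,\ldots,L_\xi s_k$ have zero $k$-jet at $f$. Let $B_k(f)$ be its image in $T_fM$. Over a dense Zariski open set $M_k$, these spaces form algebraic vector bundles $E_k$ and $B_k$.

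Let $R_k$ be the variety of $(k+1)$-jets of local biholomorphisms $\varphi:(\C^b,0)\to M_k$. Sending $\varphi$ to the $k$-jets at $0$ of $\varphi^*s_0,\ldots,\varphi^*s_k$ defines a morphism $\kappa$ from $R_k$ to a product of jet varieties. The tangent space of $R_k$ at $\varphi$ is the space of $(k+1)$-jets of vector fields at $\varphi(0)$, and the kernel of $d\kappa$ is $E_k(\varphi(0))$. So $\kappa$ has constant rank, and its fibers are smooth algebraic subvarieties with tangent spaces $E_k$. Each of them maps to $M_k$ with constant rank, and the image of the differential is $B_k$. Thus $B_k$ has an integral manifold through every point of $M_k$, whose Zariski closure has the same dimension. By Lemma \ref{L:alg}, $B_k$ defines an algebraically integrable foliation.

These foliations decrease with $k$, so they are eventually equal to one foliation $\B$. Let $f\in\bigcap M_k$. The formal vector fields in the statement form the inverse limit of the finite-dimensional spaces $E_k(f)$. By the Mittag-Leffler property, the image of this limit in $T_fM$ is $\bigcap B_k(f)=T_f\B$.
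\end{proof}

We return to an arbitrary family of free curves. Let $\T_0$ be the intersection of $\T$ with the fibers of $e_0$.

\begin{prop}\label{P:main}
Let $\sigma_1,\ldots,\sigma_r$, $r\ge0$, be algebraic transverse vector fields on $W$.
\begin{enumerate}
\item There is an algebraically integrable foliation $\B\supset\T$ on $M$ with the following property. For very general $f$ and every $w\in T_f\B$, the image of $w$ in $H^0(\PP^1,f^*N_\F)$ is the restriction to $\{f\}\times\PP^1$ of an element of $\g_f$ which commutes with $\sigma_1,\ldots,\sigma_r$.
\item The foliation $\T_0$ is algebraically integrable.
\end{enumerate}
\end{prop}
\begin{proof}
For $t\in\C\subset\PP^1$, the restriction of $T_W$ to $M\times\{t\}$ is $T_M\oplus\OO_M$. The subbundle $T_\E$ of this bundle, together with the sections $\sigma_i(\cdot,t)$ of the quotient, is a structure $s_t$ on $M$. Here $Z$ is the sum of $r$ copies of the universal quotient bundle over a Grassmannian of $\C^b\oplus\C$. Let $\B$ be the foliation given by Lemma \ref{L:Killing} for the structures $s_t$, $t=0,1,2,\ldots$

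View a formal vector field $\xi$ at $f$ as a vector field on the completion of $W$ along $\{f\}\times\PP^1$, independent of $t$. On this completion, a section of a vector bundle which vanishes on infinitely many slices is zero. Hence $\xi$ preserves all our structures if, and only if,
\begin{equation}\label{E:Killing}
     [\xi,T_\E]\subset T_\E\qquad\text{and}\qquad L_\xi\sigma_1=\cdots=L_\xi\sigma_r=0.
\end{equation}
These conditions say that the class $\bar\xi$ of $\xi$ in $N$ belongs to $\g_f$ and commutes with the $\sigma_i$. The restriction of $\bar\xi$ to $\{f\}\times\PP^1$ is the image of $\xi(f)$. Finally, vector fields tangent to $\T$ have $\bar\xi=0$, so $\T\subset\B$. This proves (1).

For (2), take $r=0$ and add the map $e_0:M\to X$ to the list of structures, with trivial action on $Z=X$. Vector fields tangent to $\T_0$ preserve the new list. Conversely, if $\xi$ preserves it, then $de_0(\xi)=0$. So the transverse vector field $\bar\xi$ vanishes on the slice $t=0$, which is transverse to $\E$. It is then zero in the completed local ring at $(f,0)$, and hence $\bar\xi=0$. Thus $\xi(f)\in T_f\T_0$, and the foliation given by Lemma \ref{L:Killing} is $\T_0$.
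\end{proof}

\section{Connecting families and quadratures}

\subsection{Algebraicity of the symmetries}
In this section $M$ is connecting, and $S$ is its symmetry bundle.

\begin{lemma}\label{L:algebraic}
The flat sections of $S$ are algebraic. If $X=\PP^n$ and $M$ is an open subset of the space of parametrized lines, they are pull-backs of rational transverse vector fields on $\PP^n$.
\end{lemma}
\begin{proof}
For large $k$ and any $t$, the jet map embeds $S$ in $e_t^*J^k_\F$. The image of a flat section is locally constant along the fibers of $e_t$, since these are tangent to $\F_t$. Hence the restriction of a flat section to a fiber of $e_t$ is the germ of a regular algebraic section.

Consider the foliation on the total space of $S$ whose leaves are the graphs of flat sections. We have just seen that, for each $t$, the horizontal lifts of the fibers of $e_t$ are algebraic. As $M$ is connecting and the connection is flat, no smaller foliation contains all these lifts. By Lemma \ref{L:alg}, our foliation is algebraically integrable. Thus general flat sections are algebraic, and all of them are by linearity.

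Now let $M$ parametrize lines in $\PP^n$, and let $\sigma$ be a flat section near $f$. Near $(f,\infty)$ it is the pull-back of a germ $\sigma'$ of transverse vector field at $f(\infty)$. The fiber $M_0$ of $e_0$ through $f$ is an open set of vectors $v\in\C^{n+1}$, corresponding to the lines $t\mapsto[v_0+tv]$ with $v_0$ fixed. The map $e_\infty:M_0\to\PP^n$ is $v\mapsto[v]$, so it is dominant with irreducible general fiber. By the first paragraph, $e_\infty^*\sigma'$ is rational on $M_0$. Therefore $\sigma'$ is rational, and $\sigma=e^*\sigma'$ by analytic continuation.
\end{proof}

\subsection{Removing superfluous quadratures}
The next lemma will control the dimension of $\HH$.

\begin{lemma}\label{L:minimal}
Let $\F$ be a foliation on $X$, and let $\A$ be the foliation by the fibers of a dominant rational map $\pi:X\dashrightarrow Y$ with irreducible general fiber. Assume that
\begin{enumerate}
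\item every rational first integral of $\A\cap\F$ is a first integral of $\A$; and
\item $\F$ is obtained by quadratures from a foliation containing $\A$.
\end{enumerate}
Then $\F$ is obtained by quadratures from $\pi^*\HH$, for a foliation $\HH$ on $Y$ of dimension $\dim\F-\dim(\A\cap\F)$.
\end{lemma}
\begin{proof}
Among the foliations in (2), choose one of minimal dimension, $\G=\pi^*\HH$. Let $\eta_1,\ldots,\eta_r$ be closed rational forms along $\G$ which define $\F$ and are linearly independent over $\C(X)$. It suffices to prove that their restrictions to $\A$ are independent. Indeed, in that case $r=\dim\A-\dim(\A\cap\F)$, while $\dim\HH=\dim\F+r-\dim\A$.

Suppose they are not. After reordering, there is a form $\eta=\sum_{i=1}^s c_i\eta_i$ which vanishes on $T_\A$, where $c_i\in\C(X)$, $c_1=1$, and $\eta_2,\ldots,\eta_s$ are independent on $T_\A$. Let $v$ be a rational vector field tangent to $\G$ with $[v,T_\A]\subset T_\A$. Then $L_v\eta$ also vanishes on $T_\A$. Since the $\eta_i$ are closed, this reads
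\begin{equation}\label{E:Lie}
    \sum_{i=2}^s v(c_i)\,\eta_i+\sum_{i=1}^s c_i\,d\big(\eta_i(v)\big)=0\quad\text{on }T_\A .
\end{equation}
If $v$ is tangent to $\A\cap\F$, the second sum vanishes and we get $v(c_i)=0$. By (1), the $c_i$ are first integrals of $\A$. For any $v$ as above, \eqref{E:Lie} therefore becomes
\[
    d\big(\eta(v)\big)=-\sum_{i=2}^s v(c_i)\,\eta_i\quad\text{on }T_\A .
\]
The right-hand side vanishes along $\A\cap\F$. By (1) again, $\eta(v)$ is a first integral of $\A$, and so $v(c_i)=0$ for all $i$.

The vector fields $v$ under consideration include all rational lifts of vector fields tangent to $\HH$, so they span $T_\G$. Hence $\eta$ is closed along $\G$. Its kernel is a foliation of smaller dimension which contains $\A$ and $\F$, and along which $\F$ is defined by $\eta_2,\ldots,\eta_r$. This contradicts the choice of $\G$.
\end{proof}

\subsection{Proof of Theorem \ref{THM:A}}
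By Lemma \ref{L:algebraic}, we can replace $M$ by a connected \'etale cover of an open subset and assume that $S$ has a basis of algebraic flat sections. They span a Lie algebra $\g$ of transverse vector fields on $W$, with $\g_f=\g$ for all $f$. Let $\rho:X'\to X$ be a smooth projective model of the algebraic closure of $\C(X)$ in $\C(W)$. Write $e':W\dashrightarrow X'$ for the induced map and $\F'=\rho^*\F$. In a rational frame of $N_\F$, the coefficients of an element of $\g$ are locally constant along the fibers of $e$, so they lie in $\C(X')$. Thus $\g$ is a Lie algebra of rational transverse vector fields for $\F'$.

Let $\mathfrak z$ be the center of $\g$, and let $T_\G\supset T_{\F'}$ be the preimage of the subsheaf of $N_{\F'}$ generically spanned by $\mathfrak z$. Choose in $\mathfrak z$ a basis of $T_\G/T_{\F'}$ over $\C(X')$, and lift it to rational vector fields. The brackets of these lifts with each other and with $T_{\F'}$ lie in $T_{\F'}$. So $\G$ is a foliation, and the dual basis consists of forms closed along $\G$. In other words, $\F'$ is obtained by quadratures from $\G$.

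Apply Proposition \ref{P:main}\,(1) to a basis of $\g$. Let us view $\T$ and $\B$ as foliations on $W$, tangent to the slices $M\times\{t\}$. The proposition says that $e'$ maps the leaves of $\B$, which are algebraic, to subvarieties tangent to $\G$. By Lemma \ref{L:alg},
\begin{equation}\label{E:inclusion}
    de'(T_\T)\subset de'(T_\B)\subset T_{\G_{\rm alg}}
\end{equation}
at a general point of $W$.

Let $F$ be the field of functions $u\in\C(X')$ such that $u\circ e'$ is a first integral of $\T$. It is algebraically closed in $\C(X')$, so it defines a map $\pi:X'\dashrightarrow Y$ with irreducible general fiber. Let $\A$ be the foliation by its fibers. By \eqref{E:inclusion}, $F$ contains the rational first integrals of $\G_{\rm alg}$, so $\A\subset\G$. By construction, $de'(T_\T)$ is tangent to $\A\cap\F'$. Hence every rational first integral of $\A\cap\F'$ belongs to $F$, and $\dim(\A\cap\F')\ge m-\nu$ by \eqref{E:rank}. Lemma \ref{L:minimal} now provides $\HH$, of dimension at most $\nu$.

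It remains to prove the last assertion. If $f^*T_\F$ has a summand of positive degree, it has a section which vanishes at $0$ and not at $\infty$. By Proposition \ref{P:main}\,(2), $e_\infty$ then maps the leaves of $\T_0$ to algebraic subvarieties of positive dimension, tangent to $\F$ and passing through general points. So if $\F$ is purely transcendental, all the $a_i$ are non-positive, and $\nu\le-\sum a_i=\deg f^*K_\F$. \qed

\subsection{Proof of Theorem \ref{THM:B}}
Let $M$ be the family of parametrized lines. By Lemma \ref{L:algebraic}, no cover of $M$ is needed in the preceding proof. The general fiber of $e$ is irreducible, so we can take $X'=\PP^n$.

For a general line, $f^*T_\F$ is a subbundle of $\OO(2)\oplus\OO(1)^{n-1}$ which does not contain the tangent direction $\OO(2)$. Hence $a_i\le1$ for all $i$, and
\[
    m-d=\sum a_i\le(m-\nu)-\nu .
\]
This gives $\nu\le d/2$. \qed

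\subsection{Proof of Corollary \ref{COR:D}}
In Theorem \ref{THM:A}, primitivity implies that $\pi^*\HH$ is either $\rho^*\F$ or the foliation with one leaf. In the second case, a non-zero closed rational $1$-form vanishes on $\rho^*\F$. It defines a foliation of codimension one containing $\rho^*\F$, which is impossible since $q\ge2$. Thus $\rho^*\F=\pi^*\HH$. The fibers of $\pi$ project to subvarieties of $X$ of dimension at least $m-\nu$ tangent to $\F$, and Lemma \ref{L:alg} gives the main assertion. If $\F$ is purely transcendental, this forces $\nu=m$, which is (1). For lines in $\PP^n$ we have $\nu\le d/2$, which gives (2). \qed

\subsection{Sharpness}\label{SS:sharp}
Let $v$ be a very general quadratic vector field on $\C^2$. Its divergence is non-zero, its quadratic part is not radial, and it has no invariant algebraic curve in $\C^2$ (see \cite[Section 25]{IY}). It has no non-zero rational transverse vector field either. Such a field would give a rational integrating factor. Its zeros and poles would be invariant curves, so it would be constant, and the divergence would vanish.

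Let $v_i$ be the copy of $v$ on the $i$-th factor of $(\C^2)^m\subset\PP^{2m}$, and let $\F$ be the foliation generated by $v_1,\ldots,v_m$. The $v_i$ extend to sections of $T_{\PP^{2m}}(1)$ which are independent in codimension one. So $K_\F=\OO(m)$ and $d=2m$. Projecting to the factors shows that $\F$ is purely transcendental. Restricting to planes parallel to the factors shows that $\F$ has no non-zero rational transverse vector field.

If $\F$ is obtained by quadratures from $\G$, the basis of $T_\G/T_\F$ dual to a basis of closed defining forms consists of rational transverse vector fields. In our example this forces $\G=\F$. The map $\pi$ of Theorem \ref{THM:B} is then generically finite, and $\dim\HH=m=d/2$.

\section{Primitive foliations}

\subsection{Transitive Lie algebras}
Let $\g$ be a finite-dimensional transitive Lie algebra of germs of vector fields on $(\C^q,0)$, with isotropy subalgebra $\h$. We use the following facts, for which we refer to \cite[Sections 2 and 3.1]{CLPT}.
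\begin{enumerate}
\item[(a)] The subalgebra $\h$ contains no non-zero ideal of $\g$, and $(\C^q,0)$ is the local quotient of the Lie group of $\g$ by that of $\h$. The $\g$-invariant germs of foliations correspond to the subalgebras between $\h$ and $\g$.
\item[(b)] The centralizer of $\g$ among formal vector fields has dimension at most $q$. Hence its normalizer has dimension at most $q+\dim\Der(\g)$.
\item[(c)] (Morozov) If $\h$ is maximal and non-zero, then either $\g$ is semisimple, or $\g=\h\ltimes\mathfrak m$, where $\h$ is reductive and $\mathfrak m$ is an abelian ideal which is a faithful irreducible $\h$-module.
\end{enumerate}

\subsection{From symmetries to a homogeneous structure}
Let $\F$ be a regular foliation on a smooth variety $U$. A \textit{flat algebra of symmetries} of $\F$ is an algebraic vector bundle $S$ with an algebraic flat connection, together with an algebraic map $S\to N_\F$ which identifies the germs of flat sections at each point with a Lie algebra of transverse vector fields. As in Section \ref{S:sym}, $S$ embeds in $J^k_\F$ for large $k$. The bracket on the fibers of $S$ is induced by the bracket $J^{k+1}_\F\times J^{k+1}_\F\to J^k_\F$, so it is algebraic.

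\begin{lemma}\label{L:normalizer}
If $\F$ is primitive and has a non-zero flat algebra of symmetries, then on a dense Zariski open set it has one whose fibers are transitive, with maximal non-zero isotropy subalgebras.
\end{lemma}
\begin{proof}
Let $S$ be the given algebra. Its image in $N_\F$ defines a foliation strictly containing $\F$. By primitivity, we can shrink $U$ so that $S\to N_\F$ is onto.

Choose $k$ such that $S$ embeds in $J^k_\F$. A holomorphic or formal transverse vector field $\sigma$ is a flat section of $S$ if, and only if, $j^{k+1}\sigma$ takes values in $S\subset J^{k+1}_\F$. Indeed, if $j^{k+1}\sigma=\sum c_i\,j^{k+1}\sigma_i$ in a flat basis $(\sigma_i)$, then differentiation gives $\sum dc_i\otimes j^k\sigma_i=0$, so the $c_i$ are constant. Hence the transverse vector fields $\tau$ which normalize the flat sections of $S$ are the solutions of the algebraic linear system $[j^{k+2}\tau,S]\subset S$. By (b) and Lemma \ref{L:connection}, after shrinking $U$ they are the flat sections of a flat algebra of symmetries $S'\supset S$.

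Fix $x\in U$. Let $\g\subset\n$ be the fibers of $S\subset S'$ at $x$, acting on the local leaf space, and let $\h\subset\kk$ be their isotropy subalgebras. Suppose that $\kk$ is not maximal in $\n$. By (a), $\n$ preserves a germ of foliation $\mathcal L$ on the local leaf space, with $0<\dim\mathcal L<q$. Let $\mathfrak l\subset\g$ consist of the elements tangent to $\mathcal L$ at $x$.

A derivation of $\g$ preserving $\h$ generates a flow on the local quotient in (a). It is therefore the bracket with an element of $\kk$, and so it preserves $\mathfrak l$. Consequently $\mathfrak l$ has a finite orbit under the algebraic group $\Aut(\g,\h)$. For $y\in U$, let $\h_y$ be the kernel of $S_y\to N_{\F,y}$. Consider the subspaces
\[
    \varphi(\mathfrak l)/\h_y\subset N_{\F,y},\qquad y\in U,\quad \varphi:(\g,\h)\xrightarrow{\ \sim\ }(S_y,\h_y),
\]
where $\varphi$ runs over all isomorphisms of pairs of Lie algebras. They form a constructible subset of a Grassmann bundle of $N_\F$, with finite fibers over $U$. This subset contains the graph of $T_{\mathcal L}$ near $x$, as one sees by taking for $\varphi$ the isomorphisms induced by the flows of $\g$. The Zariski closure of this graph is therefore generically finite over $U$. Its tautological distribution is integrable, strictly contains the pull-back of $\F$, and has positive codimension. This contradicts primitivity, so $\kk$ is maximal.

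Finally, if $\kk=0$, then maximality gives $q=1$ and $\g=\n=\C\,\partial/\partial z$ in a suitable transverse coordinate $z$. This is absurd, as $z\,\partial/\partial z$ normalizes $\g$.
\end{proof}

\begin{prop}\label{P:homogeneous}
If $\F$ is primitive and has a non-zero flat algebra of symmetries, then, after a generically finite base change, $\F$ is transversely homogeneous with a primitive model.
\end{prop}
\begin{proof}
Let $(S',\nabla)$ be given by Lemma \ref{L:normalizer}. Write $\kk_y\subset S'_y$ for the isotropy subalgebras, and $(\n,\kk)$ for this pair at a fixed point $x$. As $\kk$ is maximal and is not an ideal, it is its own normalizer in $\n$. Let $\mathfrak d=\Der(\n)$ and let $\mathfrak d_0\subset\mathfrak d$ be the stabilizer of $\kk$. We claim that
\begin{equation}\label{E:der}
     \mathfrak d=\ad(\n)+\mathfrak d_0 .
\end{equation}
This is clear if $\n$ is semisimple. Otherwise $\n=\kk\ltimes\mathfrak m$ as in (c). A derivation induces a $1$-cocycle $\kk\to\n/\kk\simeq\mathfrak m$, and \eqref{E:der} follows from $H^1(\kk,\mathfrak m)=0$. This vanishing is Whitehead's lemma when $\kk$ is semisimple. In the remaining case it holds because a central element of $\kk$ acts on $\mathfrak m$ by a non-zero scalar.

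By \eqref{E:der}, $\ad$ induces an isomorphism $\n/\kk\simeq\mathfrak d/\mathfrak d_0$. So $\mathfrak d_0$ has codimension $q$. It is maximal, since a subalgebra strictly between $\mathfrak d_0$ and $\mathfrak d$ would have a preimage strictly between $\kk$ and $\n$.

The isomorphisms $(\n,\kk)\to(S'_y,\kk_y)$ form an algebraic variety over $U$, which dominates $U$ by transitivity. After a generically finite base change, it has a rational section $\varphi$. Since the bracket of $S'$ is parallel, the rational form $\Omega=\varphi^{-1}\nabla\varphi$ takes values in $\mathfrak d$. Since $\nabla$ is flat, $d\Omega+\frac12[\Omega,\Omega]=0$.

Let $w$ be a tangent vector at a general point $y$, and choose $\tau\in S'_y$ with the same image in $N_{\F,y}$. In a flat trivialization of $S'$, the derivative of $y\mapsto\kk_y$ in the direction $w$ is, up to sign, the map $\ad(\tau):\kk_y\to S'_y/\kk_y$. It vanishes exactly when $\tau\in\kk_y$, that is, when $w$ is tangent to $\F$. On the other hand $\kk_y=\varphi_y(\kk)$, so this derivative vanishes exactly when $\Omega(w)\in\mathfrak d_0$. Thus $T_\F$ is the kernel of $\Omega$ modulo $\mathfrak d_0$. Dividing by the largest ideal of $\mathfrak d$ contained in $\mathfrak d_0$, we obtain a primitive model.
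\end{proof}

\subsection{Proof of Theorem \ref{THM:C}}
We first show that $M$ is transversely connecting. Recall that $\K$ is the foliation generated by the $\F_t$. Let $(w,v)\in T_fM\oplus T_t\PP^1$ be tangent to $\E$, with $f$ general. Extend $v$ to a vector field $\tilde v$ on $\PP^1$, and set $w'=df(\tilde v)\in H^0(\PP^1,f^*T_X)$. Then $w+w'$ is tangent to $\F_t$, and $w'$ is tangent to $\F_{t'}$, where $t'$ is a zero of $\tilde v$. So $w$ is tangent to $\K$. This shows that $\E\subset p^*\K$. The inclusion is strict, because the curves $\{f\}\times\PP^1$ are tangent to $p^*\K$ and not to $\E$.

Let $U\subset W$ be a smooth irreducible locally closed subvariety of dimension $n$, through a general point, on which $e$ is \'etale. It is transverse to $\E$, and $\E|_U$ is the pull-back of $\F$. The restriction of $p^*\K$ to $U$ strictly contains $\E|_U$ and has the same codimension as $\K$. By primitivity, this codimension is zero.

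Proposition \ref{P:finite} and Lemma \ref{L:connection} now provide the symmetry bundle $S$. If $S=0$, Proposition \ref{P:main}\,(1) with $r=0$ gives $\B=\T$, so $\T$ is algebraically integrable. By \eqref{E:rank}, $e_0$ maps its general leaves to algebraic subvarieties of dimension $m-\nu$ tangent to $\F$. By Lemma \ref{L:alg}, $\F$ is the pull-back of a foliation of dimension at most $\nu$.

If $S\ne0$, the restriction of $p^*S$ to $U$ is a non-zero flat algebra of symmetries of the primitive foliation $\E|_U$. We conclude by Proposition \ref{P:homogeneous}. \qed

\end{document}
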